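\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\lrar}{\longrightarrow}
\newcommand{\ovl}{\overline}

\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sp}{Sp}
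\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The Cobordism Hypothesis in Rank $n$:\\ a Universal Property of $\GL_n$ over the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $1$-dimensional cobordism hypothesis, proved in~\cite{har}, identifies the symmetric monoidal $\infty$-category generated by a dualizable object. We prove its counterpart for objects of rank $n$, over the $p$-complete sphere spectrum and for all $p$ and $n$. The bordism category is then replaced by the representations of the spectral general linear group. For $p>n+1$ the result says that these representations are freely generated by a dualizable object whose $(n+1)$-st exterior power vanishes and whose $n$-th exterior power is invertible. In characteristic zero this is a theorem of Iwanari. The proof combines the cobordism hypothesis with a vanishing line for tilting modules.
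\end{abstract}

\tableofcontents

\section{Introduction}

Write $\B$ for the symmetric monoidal $\infty$-category of oriented $1$-dimensional bordisms and $X_+$ for the positive point. Our starting point is the following theorem, which was conjectured in~\cite{bd}, outlined in~\cite{lur1} and proved in~\cite{har}.

\begin{thm}\label{t:ch}
For any symmetric monoidal $\infty$-category $\C$, evaluation at $X_+$ identifies the space of symmetric monoidal functors $\B\lrar\C$ with the space of dualizable objects of $\C$.
\end{thm}

The linearized homotopy category of $\B$ is the diagram category behind Deligne's $\Rep(\GL_t)$, where $t$ is the circle~\cite{del}. So Theorem~\ref{t:ch} is the homotopy coherent form of the universal property of a general linear group of indeterminate rank. The basic Tannakian question which it leaves open is what happens when the rank is fixed. Over a field of characteristic zero, Iwanari~\cite[Theorem 3.1]{iwa} showed that the derived category of $\GL_n$ is freely generated by an object $X$ with $\Lambda^{n+1}X=0$ and $\Lambda^nX$ invertible. We will answer the question over the sphere, one prime at a time.

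Fix a prime $p$ and an integer $n\geq1$. Let $\Sp$ be the $\infty$-category of $p$-local spectra, with unit $\Sph$, and put $k=\mathbb{F}_p$. A \textbf{tensor category} will mean a $p$-local, stable, presentably symmetric monoidal $\infty$-category, and a \textbf{tensor functor} will mean a colimit preserving symmetric monoidal functor. An object $K$ is \textbf{faithful} if $K\otimes-$ is conservative, and a tensor category is \textbf{$p$-complete} if $\one/p$ is faithful.

Let $\GG$ be the spectral general linear group $A\mapsto\Aut_A(A^{\oplus n})$. Its ring of functions $\OO(\GG)$ is the free $E_\infty$-ring on $n^2$ variables, with the determinant inverted. Set
$$ \Q=\Tot\,\Mod\big(\OO(\GG^\bullet)\big)^\wedge_p . $$
This is the tensor category of $p$-complete quasi-coherent sheaves on $B\GG$. Let $\Rep_n\subseteq\Q$ be the full subcategory of dualizable objects and $V\in\Rep_n$ the standard representation.

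The group $\GG$ is not flat, even after base change to $k$, since its ring of functions contains the homology of all the symmetric groups. It also cannot be replaced by the classical group in our question. Already for $n=1$, representations of the classical group classify strictly invertible objects rather than invertible ones.

Exterior powers are not available in degrees $\geq p$, so we need another way to express rank. We use the antisymmetrizers
$$ \alpha_m=\sum_{\sigma\in\Sigma_m}\mathrm{sgn}(\sigma)\,\sigma $$
together with one Schur functor. Let $\lambda$ be the partition whose columns have lengths
$$ n,\quad n-(p-1),\quad n-2(p-1),\quad\ldots $$
for as long as these are positive. Every hook length of $\lambda$ is congruent modulo $p$ to that of the last box in the same row, which lies between $1$ and $p-1$. The Young idempotent of $\lambda$ therefore has coefficients in $\ZZ_{(p)}$. We write $S_nX$ for its image on $X^{\otimes|\lambda|}$. This functor vanishes on a free module exactly when the rank is less than $n$. For $n<p$ it is $\Lambda^n$.

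\begin{define}\label{d:rank}
A dualizable object $X$ of a $p$-complete tensor category $\C$ has \textbf{rank $n$} if:
\begin{enumerate}
\item the object $S_nX$ is faithful;
\item the endomorphism $\alpha_{n+1}$ of $X^{\otimes(n+1)}$ is locally $\otimes$-nilpotent modulo $p$. That is, there is a jointly conservative family of tensor functors out of $\C$, each of which sends some tensor power of $\alpha_{n+1}$ to a multiple of $p$.
\end{enumerate}
\end{define}

Condition (2) holds, for instance, when $\alpha_{n+1}$ vanishes in the homotopy category. The object $V\in\Q$ has rank $n$, because the functor to underlying spectra is conservative. Here is our main result.

\begin{thm}[Cobordism Hypothesis in Rank $n$]\label{t:main}
\leavevmode
\begin{enumerate}
\item Let $X$ be an object of rank $n$ in a $p$-complete tensor category $\C$. Then the space of exact symmetric monoidal functors
$$ \Theta:\Rep_n\lrar\C $$
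equipped with an equivalence $\Theta(V)\simeq X$ is \textbf{contractible}.
\item There is an initial such pair $(\C,X)$, and for this pair $\Theta$ is fully faithful.
\end{enumerate}
\end{thm}

Thus every representation of $\GG$ can be evaluated on every object of rank $n$, and the natural maps between the resulting objects are precisely the $\GG$-equivariant ones. No $t$-structure or fiber functor on $\C$ is assumed. For large primes the statement simplifies.

\begin{cor}\label{c:large}
Let $p>n+1$ and let $\C$ be a $p$-complete tensor category. Evaluation at $V$ is an equivalence from the space of exact symmetric monoidal functors $\Rep_n\lrar\C$ to the space of dualizable $X\in\C$ such that $\Lambda^{n+1}X=0$ and $\Lambda^nX$ is invertible.
\end{cor}
\begin{proof}
The object $V$ has both properties, as one checks on underlying spectra, and hence so does its image under any such functor. An object with these properties has rank $n$, so the fibers of the evaluation map are contractible.
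\end{proof}

\begin{example}
Let $X$ be a finite spectrum with $n$ cells, all of even dimension. Then $\alpha_{n+1}$ vanishes in $MU$-homology, so it is $\otimes$-nilpotent by the nilpotence theorem. The finite spectrum $S_nX$ has nonzero rational homology, so it is faithful by the thick subcategory theorem (see~\cite{rav} for both). Hence the $p$-completion of $X$ has rank $n$ for every $p$.
\end{example}

An object of rank $n$ need not be locally free in any sense, so Theorem~\ref{t:main} does not follow from descent. The next corollary shows that an odd sphere has rank $p-1$. For $p$ odd its symmetric square is zero, so it does not become free of that rank over any nonzero algebra.

\begin{cor}\label{c:super}
Let $n=a+(p-1)b$ with $a,b\geq0$. There is an essentially unique exact symmetric monoidal functor $\Rep_n\lrar\Sp^\wedge_p$ which sends $V$ to the completion of $\Sph^{\oplus a}\oplus\Sph[1]^{\oplus b}$. Consequently the dimension of $V$, as an element of $\pi_0\End_{\Q}(\one)$, equals $n$ if and only if $p>n+1$.
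\end{cor}
\begin{proof}
Call this object $X$. The endomorphism $\alpha_{n+1}$ is given by an integer matrix. A basis tensor of length $n+1$ either repeats an even vector, and is then killed, or contains some odd vector at least $p$ times, and is then sent to a multiple of $p!$. So $\alpha_{n+1}$ is divisible by $p$. The object $S_nX$ is a sum of spheres. It is nonzero by the hook theorem of~\cite{br}, since the $(b+1)$-st column of $\lambda$ has length $a$. Thus $X$ has rank $n$.

The resulting functor sends $\dim V$ to $a-b=n-pb$, and if $p\leq n+1$ we may take $b=1$. If $p>n+1$ then $\alpha_{n+1}$ vanishes on $V^{\otimes(n+1)}$. So does its partial trace $(\dim V-n)\alpha_n$, and $\Lambda^nV$ is invertible.
\end{proof}

\begin{rem}
The closest earlier result is Iwanari's theorem quoted above. Its analogue for additive categories in characteristic zero was conjectured in~\cite{bt} and proved in~\cite{cou}. In positive characteristic, recent Tannakian theories~\cite{nt,ms} equip the categories with derived symmetric powers as extra structure. Theorem~\ref{t:main} uses only the symmetric monoidal structure. The use of the linearized bordism category as a universal stable category appears, over $\mathbb{Q}$, in~\cite{bhr}. The use of $p$-local Young idempotents in homotopy theory goes back to Jeff Smith~\cite[Appendix C]{rav}. Moving vanishing lines along iterated bar constructions, as we do in Lemma~\ref{l:slope}, is a technique of~\cite{gkrw}.
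\end{rem}

\begin{rem}
For $p\leq n+1$ we do not classify those functors out of $\Rep_n$ for which the image of $V$ fails to have rank $n$. We also do not know whether condition (2) can be replaced in general by the equation $S_{n+1}X=0$.
\end{rem}

We now explain how bordisms enter the proof. Let
$$ \PP=\Fun(\B^{\mathrm{op}},\Sp) $$
with the Day convolution product. Its representable objects are the tensor products of copies of $X_+$ and $X_+^\vee$. We call them \textbf{words}. By Theorem~\ref{t:ch}, tensor functors $\PP\lrar\C$ correspond to dualizable objects of $\C$. We write $S$ for $S_nX_+$, and also for its image under any tensor functor.

Let $\Phi:\PP\lrar\Q$ classify $V$. Let $\Psi$ be its right adjoint and put $\widehat{\one}=\Psi(\one)$. The value of $\widehat\one$ on a word is the spectrum of $\GG$-invariant functionals on it, so the map $\one\lrar\widehat\one$ compares bordisms with invariant theory over the sphere.

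To study this map we use classical invariant theory as an intermediary. Let $G$ be the classical group $\GL_n$ over $k$, and let $H\in\PP$ be the discrete commutative algebra
$$ H(x)=\Hom_G(x(k^n),k). $$
Let $F$ be the fiber of $\one\lrar H$. The first step shows that, after tensoring with $S$, the algebra $\widehat\one$ is the $F$-adic completion of $\one$.

\begin{thm}[Rank $n$ Hypothesis -- Completed Form]\label{t:completed}
The fiber of $S\lrar S\otimes\widehat\one$ is $\lim_s S\otimes F^{\otimes s}$.
\end{thm}

The same method shows that words account for all representations, again after tensoring with $S$.

\begin{thm}[Generation]\label{t:generation}
For every $U\in\Rep_n$, the object $S\otimes U$ lies in the thick subcategory $\Rep'_n\subseteq\Rep_n$ generated by the words in $V$ and $V^\vee$.
\end{thm}

The main computation is in \S\ref{s:tilting}. It describes $F$ in terms of tilting modules for $G$, using Theorem~\ref{t:ch}. In \S\ref{s:completed} we deduce Theorems~\ref{t:completed} and~\ref{t:generation}. In \S\ref{s:final} we show that the completion is invisible to objects of rank $n$, which gives Theorem~\ref{t:main}.

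\section{Tilting Modules over the Bordism Category}\label{s:tilting}

We write $\map$ for mapping spectra. For real $c$, ``$c$-connective'' means concentrated in homological degrees $\geq c$. For an object $K$ of a tensor category $\C$, let $\C_K$ be the Bousfield localization which kills the objects $M$ with $K\otimes M=0$. A tensor functor which sends $K$ to a faithful object factors uniquely through $\C_K$.

We will use the following formal facts (see~\cite{lur2} and~\cite{mnn}). Let $\varphi^*:\A\lrar\C$ be a tensor functor between tensor categories with compact units, where $\A$ is generated by dualizable objects. Then the right adjoint $\varphi_*$ preserves colimits, satisfies the projection formula, and commutes with base change along tensor functors out of $\A$. If $\varphi_*$ is conservative then $\C\simeq\Mod_{\varphi_*\one}(\A)$. If $K\in\A$ is compact then $\A_K$ is the Ind-completion of the thick tensor ideal of compact objects generated by $K$.

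In this section $V$ denotes the standard representation of the classical group $G$. We need four facts from representation theory. For the first two, which hold equally for $G\times G$, see~\cite[II.E and II.A]{jan}. The third is in~\cite{erd} and the fourth is in~\cite{dp}.
\begin{enumerate}
\item[(T1)] The tilting modules include the $\Lambda^iV$ and are closed under tensor products, duals and summands. There are no higher Ext groups between them, and their bounded homotopy category is $D^b(\Rep G)$. The indecomposable ones $T(\mu)$ are indexed by their highest weights, which have multiplicity one.
\item[(T2)] The modules whose dominant weights lie in a given finite saturated set are the modules over a finite dimensional algebra of finite global dimension, a generalized Schur algebra. Their Ext groups over this algebra and over $G$ agree.
\item[(T3)] If $\mu$ is a partition of $d$ with at most $n$ parts, and no positive part occurs $p$ times, then $T(\mu)$ is a summand of $V^{\otimes d}$.
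\item[(T4)] The map $k[\Sigma_d]\lrar\End_G(V^{\otimes d})$ is surjective. Its kernel is zero for $d\leq n$, and is otherwise the two-sided ideal generated by $\alpha_{n+1}$.
\end{enumerate}

Put $\T=\Ind D^b(\Rep G)$ and $\PP_k=\PP\otimes\Mod_k$. We have tensor functors
$$ \PP\lrar\PP_k\stackrel{g^*}{\lrar}\T\stackrel{\omega}{\lrar}\QCoh(BG), $$
where $g^*X_+=V$. Let $f^*:\PP\lrar\T$ be the composite of the first two, so that $H=f_*\one$. Let $\iota^*:\T\lrar\Mod_k$ be the forgetful functor. Let $\varepsilon^*:\PP\lrar\Sp$ classify $\Sph^{\oplus n}$, and put $E=\varepsilon_*\Sph$.

Give $\PP$ and $\PP_k$ the pointwise $t$-structures. By (T4) the map $\one\lrar H$ is surjective on $\pi_0$, so $F$ is connective. Call $N\in\T$ \textbf{connective} if $\map(x,N)$ is connective for all tilting modules $x$. Equivalently, $N$ is built from tilting modules by colimits. This is not the standard $t$-structure. It is compatible with tensor products, and the functors $f^*,f_*,g^*,g_*$ and $\iota_*$ preserve connectivity.

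Let $J$ be the class of summands of the modules $S\otimes z$, with $z$ tilting. It is closed under duals, because $S^\vee$ is a retract of $S^\vee\otimes S\otimes S^\vee$. The localization $\T_S$ is compactly generated by $J$. The functors $\map(x,-)$ for $x\in J$ factor through $\T_S$, and so does $\omega$. We define connectivity in $\T_S$ as in $\T$, using only the modules in $J$. It is again compatible with tensor products, and $\T\lrar\T_S$ preserves it.

The functor $\omega$ is not fully faithful in general, and this is the main difficulty in characteristic $p$. We will show that it behaves well on the objects which come from $\PP$.

\begin{define}
An object $N\in\T$ is \textbf{$\omega$-complete} if
$$ \map_\T(x,N)\lrar\map_{BG}(\omega x,\omega N) $$
is an equivalence for all $x\in J$. This depends only on the image of $N$ in $\T_S$.
\end{define}

\begin{thm}\label{t:tilting}
\leavevmode
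\begin{enumerate}
\item The objects $(f^*F)^{\otimes s}$ are $\omega$-complete for all $s\geq0$.
\item The object $f^*E\otimes N$ is $\omega$-complete for every connective $N\in\T$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with the property for which $S$ was chosen.

\begin{lem}\label{l:words}
The modules $S$ and $S\otimes\det$ are summands of tensor powers of $V$. Every module in $J$ is a summand of a finite sum of words in $V$ and $V^\vee$.
\end{lem}
\begin{proof}
We claim that if $T(\mu)\in J$ then no $p$ entries of $\mu\in\ZZ^n$ are equal. We may assume $n\geq p$. Let $C_p\subseteq G$ be generated by the permutation matrix of a $p$-cycle, so that $V\cong k^{n-p}\oplus k[C_p]$ as a $C_p$-module. Then $V^{\otimes d}$ is, $\Sigma_d$-equivariantly, the sum of $(k^{n-p})^{\otimes d}$ and a free $C_p$-module. Since $S_n(k^{n-p})=0$, the module $S$ is free over $C_p$. Hence so is every module in $J$.

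Suppose that $\mu_i=\dots=\mu_{i+p-1}$. Consider the weights $\nu$ of $T(\mu)$ which agree with $\mu$ outside these $p$ positions. Their weight spaces form a direct summand for the corresponding subgroup $\GL_p$. Every permutation of such a $\nu$ is $\leq\mu$, which forces $\nu=\mu$. This summand is therefore a line, so $T(\mu)$ is not free over $C_p$. This proves the claim.

By (T3), every $T(\mu)\in J$ with non-negative entries is a summand of a tensor power of $V$. The module $S$ has the Weyl character of $\lambda$, so it is indecomposable, and this gives the first assertion.

Now let $x\in J$ be indecomposable. For large $N$ both $y=x\otimes\det^N$ and $y'=x\otimes\det^{2N}$ are summands of tensor powers. The module $x$ is a retract of $x\otimes x\otimes x^\vee\cong y\otimes y\otimes(y')^\vee$.
\end{proof}

Next we compute the comonad $g^*g_*$. Form the pushout of tensor categories
$$ \E=\T\otimes_{\PP_k}\T, $$
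with structure maps $i_1^*,i_2^*:\T\lrar\E$ and codiagonal $\Delta^*:\E\lrar\T$. By base change, $g^*g_*\simeq i_{1*}i_2^*$.

The cobordism hypothesis describes $\E$ explicitly. The category $\T\otimes_k\T$ is the analogue of $\T$ for $G\times G$. Let $V_1,V_2$ be its two standard representations and put $W=V_1\otimes V_2^\vee$. By Theorem~\ref{t:ch}, $\E$ is obtained from $\T\otimes_k\T$ by adjoining an equivalence $V_1\simeq V_2$. Let $R=\Free(W)$ be the free $E_\infty$-algebra on $W$. It carries the universal map
$$ u:V_1\otimes R\lrar V_2\otimes R. $$
Killing the compact cofiber of $u$ gives an idempotent $R$-algebra $R'$, and
$$ \E\simeq\Mod_{R'}(\T\otimes_k\T). $$
We compare $R$ with the \textbf{classical} symmetric algebra $\Sym(W)=\bigoplus_d\Sym^d(W)$, which is an $R$-algebra. Let $\E_S$ be the localization of $\E$ at $i_1^*S\simeq i_2^*S$.

\begin{lem}\label{l:pushout}
\leavevmode
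\begin{enumerate}
\item The category $\E_S$ is compactly generated by the objects $i_1^*x$ with $x\in J$.
\item The algebra map $\Sym(W)\otimes_RR'\lrar\Delta_*\one$, adjoint to evaluation at the identity matrix, is an equivalence in $\E_S$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{l:words}, each $x\in J$ is the image of an idempotent endomorphism of a sum of words. By (T4) this endomorphism lifts to an endomorphism in $\PP_k$. Since $i_1^*g^*\simeq i_2^*g^*$, it follows that $i_1^*x\simeq i_2^*x$. The category $\E_S$ is compactly generated by the objects $i_1^*z_1\otimes i_2^*(S\otimes z_2)$ with $z_1,z_2$ tilting. These are equivalent to $i_1^*(z_1\otimes S\otimes z_2)$, which proves (1).

For a polynomial representation $z$, the generic matrix induces a map
$$ u_z:z(V_1)\otimes\Sym(W)\lrar z(V_2)\otimes\Sym(W), $$
which is natural and multiplicative in $z$. If $z$ is a summand of a tensor power of $V$, then $u_z$ becomes invertible after applying $-\otimes_RR'$. By Lemma~\ref{l:words} this applies to $u_S$ and to $u_S\otimes u_{\det}$. Hence $u_{\det}$ becomes invertible in $\E_S$.

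As a $\Sym(W)$-module in $\T\otimes_k\T$, the object $\Delta_*\one$ is the telescope of multiplication by $u_{\det}$, with the appropriate twists by determinants. To see this, test on compact objects. The classical telescope is the regular bimodule $\OO(G)$, rational cohomology commutes with filtered colimits of modules, and Shapiro's lemma applies to the diagonal $G\subseteq G\times G$.

Now apply $-\otimes_RR'$. This leaves $\Delta_*\one$ unchanged, and it turns all the maps of the telescope into equivalences in $\E_S$. This proves (2).
\end{proof}

Put $\gl=V\otimes V^\vee$, and consider the graded augmented algebra
$$ D=\Sym(\gl)\otimes_{\Free(\gl)}\one=\bigoplus_{d\geq0}D_d $$
in $\T$. Here $\gl$ has grade $1$ and maps to zero in $\one$. A bar over an augmented algebra will denote its augmentation ideal, so $\ovl D=\bigoplus_{d>0}D_d$.

We say that $N\in\T_S$ is \textbf{approximated} by $N_0,N_1,\ldots$ if there is a tower
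$$ \cdots\lrar N^{(1)}\lrar N^{(0)}=N $$
of connective objects whose connectivity tends to infinity, such that $N_s$ is the cofiber of $N^{(s+1)}\lrar N^{(s)}$.

\begin{lem}\label{l:comonad}
In $\T_S$ the object $\ovl D$ is $2$-connective. For connective $M\in\T$, the object $g^*g_*M$ is approximated by the objects $M\otimes(\ovl D[-1])^{\otimes s}$, $s\geq0$.
\end{lem}
\begin{proof}
Put $Q_k=g^*g_*\one\simeq i_{1*}\one$. This object is connective, so the spectra
$$ \map(i_1^*x,i_1^*x')\simeq\map(x,Q_k\otimes x') $$
are connective for $x,x'\in J$. By Lemma~\ref{l:pushout}(1), an object of $\E_S$ is therefore built from the $i_1^*x$ by colimits if and only if its image under $i_{1*}$ is connective in $\T_S$. Call such objects connective. They are closed under tensor products, and $\Delta^*$ sends them to connective objects of $\T_S$.

Let $I$ be the fiber of $\one\lrar\Delta_*\one$ in $\E$. Since $i_{1*}\Delta_*$ is the identity, $i_{1*}I$ is the fiber of a retraction $Q_k\lrar\one$ of the unit. It is thus the cofiber of the unit, which is $g^*$ applied to the cofiber of $\one\lrar g_*\one$. By (T4) this is $1$-connective. Hence $I$ is $1$-connective in $\E_S$, and $\Delta^*I$ is $1$-connective in $\T_S$.

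By Lemma~\ref{l:pushout}(2) we have $\Delta^*\Delta_*\one\simeq\Sym(\gl)\otimes_{\Free(\gl)}\one$ in $\T_S$, where now $\gl$ maps to $\one$ by the trace. The map $(\mathrm{id},\mathrm{tr}):\gl\lrar\gl\oplus\one$ induces compatible automorphisms of $\Free(\gl)$ and $\Sym(\gl)$, which identify this algebra with $D$. Therefore $\Delta^*I\simeq\ovl D[-1]$, and the first assertion follows.

For the second, note that $i_2^*M$ is connective because $g^*g_*M$ is. So the $s$-th term of the tower $i_{1*}(i_2^*M\otimes I^{\otimes s})$ is $s$-connective. By the projection formula for $\Delta$, the successive cofibers are
$$ i_{1*}\big(i_2^*M\otimes I^{\otimes s}\otimes\Delta_*\one\big)\simeq M\otimes(\Delta^*I)^{\otimes s}. $$
\end{proof}

The next lemma is the vanishing line. Its slope is positive because the rank is finite.

\begin{lem}\label{l:slope}
The object $D_d$ is $(d/n)$-connective in $\T_S$.
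\end{lem}
\begin{proof}
For an augmented commutative algebra $A$, let $\Br A=\one\otimes_A\one$. The augmentation ideal of $\Br A$ has an increasing filtration with layers $\ovl A^{\otimes\ell}[\ell]$ for $\ell\geq1$. The functor of derived indecomposables
$$ L(A)=\colim_m\,\ovl{\Br^mA}\,[-m] $$
preserves colimits and sends $\Free(M)$ to $M$ (see~\cite{bm} and~\cite[\S7.3.4]{lur2}). So $L(D)_1=0$, and for $d\geq2$ the object $L(D)_d$ is the restriction to the diagonal of $L(\Sym W)_d\in\T\otimes_k\T$.

We first estimate the underlying complex of vector spaces of $L(\Sym W)_d$. The homotopy ring of $\Br\Sym W$ is an exterior algebra, with grade $d$ in degree $d$. Exterior algebras are Koszul, so the grade $d$ part of $\Br^2\Sym W$ lies in degree $2d$. By the filtration above and induction on $m\geq2$, the grade $d$ part of $\Br^m\Sym W$ is $(2d+m-2)$-connective for $d>0$. Hence the underlying complex of $L(\Sym W)_d$ is $(2d-2)$-connective.

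We now convert this into an estimate in $\T$. The object $L(\Sym W)_d$ lies in the localizing subcategory generated by the modules which are polynomial of degree $d$ in $V_1$ and of degree $d$ in $V_2^\vee$. By (T2) this subcategory is the derived category of a Schur algebra for $G\times G$. The projective modules of that algebra are summands of sums of the modules
$$ \Gamma^{\mu_1}V_1\otimes\dots\otimes\Gamma^{\mu_n}V_1\otimes\Gamma^{\nu_1}V_2^\vee\otimes\dots\otimes\Gamma^{\nu_n}V_2^\vee,\qquad |\mu|=|\nu|=d, $$
where $\Gamma$ denotes divided powers. So $L(\Sym W)_d$ is built by colimits from the $(2d-2)$-fold shifts of these modules.

By Koszul duality, $\Gamma^rV[r]$ is the grade $r$ part of the normalized bar complex of the exterior algebra $\Lambda V$. In degree $\ell$ this complex is a sum of tilting modules
$$ \Lambda^{r_1}V\otimes\dots\otimes\Lambda^{r_\ell}V,\qquad r_1+\dots+r_\ell=r. $$
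These vanish unless $\ell\geq r/n$. So $\Gamma^rV$ is $(r/n-r)$-connective in $\T$, and the same holds for $\Gamma^rV^\vee$. It follows that $L(D)_d$ is $(2d/n-2)$-connective in $\T$.

From here on we work in $\T_S$. Since $\ovl D$ is $2$-connective there, so is $L(D)$. Averaging the two bounds shows that $L(D)_d$ is $(d/n)$-connective.

Finally we prove, by induction on $d\geq1$, that $(\Br^mD)_d[-m]$ is $(d/n)$-connective for all $m\geq0$. The cofiber of
$$ (\Br^mD)_d[-m]\lrar(\Br^{m+1}D)_d[-m-1] $$
is filtered by the layers with $\ell\geq2$, which involve only grades smaller than $d$. By induction the $\ell$-th layer is $\big(d/n+(\ell-1)(m+1)\big)$-connective. Hence the map $(\Br^mD)_d[-m]\lrar L(D)_d$ has a $(d/n+1)$-connective cofiber, and its source is $(d/n)$-connective. The case $m=0$ is the lemma.
\end{proof}

We can now prove the theorem. We use three sources of $\omega$-complete objects.

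First, say that an object has \textbf{bounded weights} if it lies in the localizing subcategory generated by finitely many finite dimensional modules. By (T2) it then lies in the derived category of a generalized Schur algebra. The functor $\omega$ is fully faithful on that category. For homologically bounded above complexes this is the comparison of Ext groups, and the general case follows from Postnikov towers. So objects of bounded weights are $\omega$-complete.

Second, every object $\iota_*M$ is $\omega$-complete. Indeed $\omega\iota_*M\simeq\OO(G)\otimes M$, and both mapping spectra are $x^\vee\otimes M$.

Third, an object $N$ which is approximated by $\omega$-complete objects is $\omega$-complete. Indeed $\lim_s\map(x,N^{(s)})=0$ for $x\in J$. Moreover the objects $\omega N^{(s)}$ are increasingly connective in the standard $t$-structure on $\QCoh(BG)$, which is left complete, so their limit vanishes too.

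Let $\K$ be the smallest class in $\T_S$ which contains the connective objects of bounded weights and is closed under approximation. Its members are connective and $\omega$-complete. Tensoring with a connective object preserves approximations, so $\K$ is closed under tensor products.

Each $D_d$ has bounded weights. By Lemmas~\ref{l:comonad} and~\ref{l:slope}, the object $\ovl D[-1]$ is approximated by the $D_d[-1]$, so it lies in $\K$. Lemma~\ref{l:comonad} then gives $Q_k\in\K$. To pass from $k$ to the sphere, write
$$ f^*H\simeq g^*\big((k\otimes_\Sph k)\otimes_kg_*\one\big). $$
The Whitehead tower of the bimodule $k\otimes_\Sph k$ shows that $f^*H$ is approximated by the objects $\pi_j(k\otimes_\Sph k)[j]\otimes Q_k$. Hence $f^*H\in\K$. The counit $f^*H\lrar\one$ is a retraction of the unit, so $f^*F[1]$ is a retract of $f^*H$. Taking tensor powers proves (1).

For (2), base change gives $k\otimes E\simeq g_*\iota_*k$, and so $f^*E\simeq g^*g_*\iota_*k$. By Lemma~\ref{l:comonad}, the object $f^*E\otimes N$ is approximated by objects of the form $\iota_*k\otimes N'\simeq\iota_*\iota^*N'$. These are $\omega$-complete, and Theorem~\ref{t:tilting} follows.
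\end{proof}

\section{The Completed Form of the Hypothesis}\label{s:completed}

We now bring in the spectral group. By Theorem~\ref{t:ch}, the pushout $\Sp\otimes_\PP\Sp$ along two copies of $\varepsilon^*$ classifies automorphisms of $\one^{\oplus n}$. It is therefore $\Mod(\OO(\GG))$. Since $\Sp\simeq\Mod_E(\PP)$, we obtain an equivalence of cosimplicial tensor categories
$$ \Mod\big(\OO(\GG^\bullet)\big)\simeq\Mod_{E^{\otimes(\bullet+1)}}(\PP). $$
Let $\rho:BG\lrar B\GG$ classify the tautological bundle, so that $\rho^*\Phi\simeq\omega f^*$. The functor $\rho^*$ sends $\Rep_n$ to $D^b(\Rep G)$. It is conservative on $\Rep_n$, because a dualizable $p$-complete spectrum is finite modulo $p$, and so vanishes if its $k$-homology does.

\begin{lem}\label{l:basechange}
Let $U\in\Rep_n$ and let $N\in\T$ be connective. The map
$$ \map_\Q(U,\Phi f_*N)\lrar\map_{BG}(\rho^*U,\omega N) $$
induced by $\rho^*$ and the counit $f^*f_*N\lrar N$ is an equivalence.
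\end{lem}
\begin{proof}
The pullback along $\rho$ of the cover $\GG^\bullet\lrar B\GG$ is the relative spectrum of $(\omega f^*E)^{\otimes(\bullet+1)}$ over $BG$. Its augmentation splits after pulling back to any $G^i$, since the tautological bundle is trivial there. So both sides may be computed as totalizations over these covers, and it suffices to compare them in each cosimplicial degree $j$.

In degree $j$, the map for $U$ is obtained from the map for $\one$ by tensoring with the dual of the underlying spectrum of $U$. For $U=\one$, the projection formula identifies it with
$$ \map_\T(\one,N')\lrar\map_{BG}(\one,\omega N'),\qquad N'=N\otimes(f^*E)^{\otimes(j+1)}. $$
By Theorem~\ref{t:tilting}(2), this map is an equivalence when $N'$ is replaced by $S^\vee\otimes N'$. But $S^\vee\otimes E\simeq\varepsilon_*\varepsilon^*S^\vee$ is a nonzero sum of copies of $E$. Hence $N'$ is a retract of $S^\vee\otimes N'$.
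\end{proof}

Call a tower in $\PP$ or in $\Sp$ \textbf{pro-null} if each of its towers of homotopy objects is pro-zero. Such a tower has limit zero. We will use the following standard observation twice.

\begin{lem}\label{l:pronull}
Let $e:F'\lrar\one$ be a map in $\PP$ or in $\Sp$, with $F'$ connective. Let $M$ be bounded below. Suppose that each $\pi_iM$ is a finite extension of discrete objects $M'$ for which $e\otimes M'$ is null. Then the tower $M\otimes(F')^{\otimes s}$ is pro-null.
\end{lem}
\begin{proof}
The conclusion holds for each $M'$, and it is stable under shifts and extensions. It therefore holds for each truncation $\tau_{\leq i}M$. The $i$-th homotopy object of $M\otimes(F')^{\otimes s}$ depends only on $\tau_{\leq i}M$.
\end{proof}

Write $\one/F^s$ for the cofiber of $F^{\otimes s}\lrar\one$, and put $N_s=(f^*F)^{\otimes s}$. Each $N_s$ is connective in $\T$. The fiber of $\one/F^{s+1}\lrar\one/F^s$ is $F^{\otimes s}\otimes H\simeq f_*N_s$.

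\begin{lem}\label{l:adams}
For every $U\in\Rep_n$ we have
$$ \map_\Q(U,\one)\simeq\lim_s\,\map_\Q\big(U,\Phi(\one/F^s)\big). $$
\end{lem}
\begin{proof}
We must show that $\lim_s\map_\Q(U,\Phi F^{\otimes s})=0$. This can be checked in each cosimplicial degree and modulo $p$. There the tower has the form $M\otimes(\varepsilon^*F)^{\otimes s}$, where $M$ is bounded below and its homotopy groups are killed by $p^2$.

The counit $f^*H\lrar\one$ gives a ring map $\varepsilon^*H\lrar k$. So $\varepsilon^*F\lrar\Sph$ becomes null after tensoring with $k$, and Lemma~\ref{l:pronull} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:completed}]
Let $y$ be the tensor product of $S^\vee$ with a word, so that $f^*y\in J$. Consider the maps
$$ \map_\PP(y,f_*N_s)\lrar\map_\Q(\Phi y,\Phi f_*N_s)\lrar\map_{BG}(\omega f^*y,\omega N_s). $$
The composite is an equivalence by Theorem~\ref{t:tilting}(1), and the second map is one by Lemma~\ref{l:basechange}. So the first map is an equivalence. By induction on $s$, it follows that
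$$ S\otimes\one/F^s\lrar S\otimes\Psi\Phi(\one/F^s) $$
is an equivalence. By Lemma~\ref{l:adams}, the limit of the targets is $S\otimes\widehat\one$.
\end{proof}

The same tower gives a vanishing theorem for the cohomology of $\GG$.

\begin{lem}\label{l:vanishing}
Let $U\in\Rep_n$. Suppose that $\rho^*U$ is represented by a bounded complex of modules in $J$, placed in non-negative homological degrees. Then $\map_\Q(\one,U)$ is connective, and
$$ \pi_0\map_\Q(\one,U)\lrar\pi_0\map_{BG}(\one,\rho^*U) $$
is surjective.
\end{lem}
\begin{proof}
By Lemma~\ref{l:adams}, Lemma~\ref{l:basechange} and Theorem~\ref{t:tilting}(1), the spectrum $\map_\Q(U^\vee,\one)$ is the limit of a tower with layers $\map_\T(\rho^*U^\vee,N_s)$. The complex $\rho^*U^\vee$ consists of modules in $J$ in non-positive degrees, so these layers are connective. The maps of the tower are then surjective on $\pi_0$. Hence the limit is connective, and it surjects on $\pi_0$ onto the layer $s=0$.
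\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generation}]
By (T1), the restriction of $S\otimes U$ to $G$ is a bounded complex of modules in $J$. So it is enough to prove that any $U'\in\Rep_n$ whose restriction is a complex
$$ x_b\lrar\cdots\lrar x_0,\qquad x_i\in J, $$
lies in $\Rep_n'$. We argue by induction on $b$.

The module $x_0$ is a retract of some $S\otimes z$, and hence of $S\otimes(S^\vee\otimes S\otimes z)$. By Lemma~\ref{l:words} we can therefore choose $y\in\Rep'_n$, a tensor product of $S$ with a finite sum of words, such that $\rho^*y\cong x_0\oplus x'$. Here $x'\in J$. Applying Lemma~\ref{l:vanishing} to $y^\vee\otimes U'$, we lift the composite $\rho^*y\lrar x_0\lrar\rho^*U'$ to a map $y\lrar U'$.

If $b\geq1$, the cofiber of this map restricts to a complex $x_b\lrar\cdots\lrar x_1\oplus x'$ in degrees $1,\dots,b$, and we conclude by induction.

If $b=0$, apply Lemma~\ref{l:vanishing} to $(U')^\vee\otimes y$ to lift the inclusion $x_0\lrar\rho^*y$ as well. The composite $U'\lrar y\lrar U'$ restricts to the identity, so it is an equivalence. Thus $U'$ is a retract of $y$.
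\end{proof}

\section{From the Completed Form to Objects of Rank $n$}\label{s:final}

We first express Definition~\ref{d:rank} as the faithfulness of a single object of $\PP$. Let
$$ z=X_+^{\otimes(n+1)}\otimes(X_+^\vee)^{\otimes(n+1)}, $$
and let $\alpha:z\lrar\one$ be the mate of $\alpha_{n+1}$.

Any map $w\lrar\one$ can be killed universally in a commutative algebra, namely $\one\otimes_{\Free(w)}\one$. This algebra has an increasing filtration with layers $(w[1]^{\otimes j})_{h\Sigma_j}$ for $j\geq0$. Let $A_0$ be the algebra which kills $\alpha$. For $m\geq1$, let $A_m$ be the algebra which kills the map
$$ z^{\otimes m}\otimes(\one/p)^\vee\lrar\one $$
adjoint to the reduction of $\alpha^{\otimes m}$ modulo $p$. All the $A_m$ are connective. For $m\geq1$, a tensor functor out of $\PP$ makes $\alpha^{\otimes m}$ divisible by $p$ if and only if the image of $A_m$ admits an algebra map to the unit. Put
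$$ \kappa=S/p,\qquad K=\kappa\otimes\bigoplus_{m\geq1}A_m. $$

\begin{lem}\label{l:K}
A dualizable object $X$ of a $p$-complete tensor category $\C$ has rank $n$ if and only if the corresponding functor $\PP\lrar\C$ sends $K$ to a faithful object.
\end{lem}
\begin{proof}
A tensor product is faithful exactly when both factors are. Faithfulness of $\kappa$ is condition (1). If $\bigoplus A_m$ is faithful, then the functors $\C\lrar\Mod_{A_m}(\C)$ witness condition (2). Conversely, an object annihilated by all the $A_m$ is killed by every functor in a family as in (2), so it vanishes.
\end{proof}

The next lemma is where the description of the kernel in (T4) is used.

\begin{lem}\label{l:nil}
For all $m\geq0$ and all $i$, the object $\pi_i(\kappa\otimes A_m)$ is a finite extension of discrete $H$-modules.
\end{lem}
\begin{proof}
Let $t:\one\lrar\one$ be the circle. On a word with $d$ letters of each sign, the presheaf $\pi_0\one$ takes the value $\ZZ_{(p)}[t][\Sigma_d]$. On all other words it vanishes. By (T4), $H$ is therefore the quotient of $\pi_0\one$ by the images of the three maps $p$, $t-n$ and $\alpha$. So a discrete object is an $H$-module exactly when these three maps act on it by zero.

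Tensoring with a word is $t$-exact. It thus suffices to show that some tensor power of each of the three maps becomes null after tensoring with $\kappa\otimes A_m$. The powers of the ideal which they generate will then give the required finite filtration.

For $p$ this holds because $p^2$ is null on $\one/p$. By the definition of $A_m$, it follows that $\alpha^{\otimes j}\otimes A_m/p$ is null for some $j$.

The partial trace of $\alpha_{n+1}$ is $(t-n)\alpha_n$. The Young idempotent of $\lambda$ has $\alpha_n$ as a factor, coming from its first column. So $(t-n)\mathrm{id}_S$ lies in the tensor ideal of morphisms generated by $\alpha$, and $(t-n)^j$ is null on $S^{\otimes j}\otimes A_m/p$. Since $S$ is a retract of $S^{\otimes j}\otimes(S^\vee)^{\otimes(j-1)}$, the map $(t-n)^j$ is null on $\kappa\otimes A_m$ as well.
\end{proof}

\begin{lem}\label{l:invisible}
The map $\one\lrar\widehat\one$ becomes an equivalence after tensoring with $K$.
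\end{lem}
\begin{proof}
By Theorem~\ref{t:completed}, the fiber of $\kappa\lrar\kappa\otimes\widehat\one$ is
$$ Z=\lim_s\,\kappa\otimes F^{\otimes s}, $$
which is $(-1)$-connective. Since $\kappa$ is a retract of $\kappa\otimes\kappa\otimes\kappa^\vee$, it suffices to show that $Z\otimes K=0$.

Consider the bounded below objects $M$ for which $M\otimes-$ commutes with limits of towers of connective objects. They include the compact objects and are closed under extensions. They also include any $M$ which receives maps from such objects with arbitrarily highly connective cofibers. The layers $(z[1]^{\otimes j})_{h\Sigma_j}$ are of this kind, because $B\Sigma_j$ has finite skeleta. The $j$-th layer is $j$-connective, so $A_0$ is of this kind too. Therefore
$$ Z\otimes A_0\simeq\lim_s\,\kappa\otimes A_0\otimes F^{\otimes s}. $$

The map $F\lrar\one$ becomes null after tensoring with any $H$-module. By Lemmas~\ref{l:nil} and~\ref{l:pronull}, the limit on the right is zero. There is an algebra map $A_0\lrar H$, so $Z\otimes M=0$ for every $H$-module $M$.

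By Lemma~\ref{l:nil} again, $Z$ annihilates every Postnikov truncation of $\kappa\otimes A_m$. As $Z$ is bounded below, it annihilates $\kappa\otimes A_m$ itself.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider the tensor functors classified by $V$,
$$ \PP\lrar\Ind(\Rep'_n)\lrar\Ind(\Rep_n). $$
We claim that both become equivalences after localizing at $K$.

The words generate $\Ind(\Rep'_n)$, so this category is $\Mod_{\widehat\one}(\PP)$. The claim for the first functor is then Lemma~\ref{l:invisible}.

The second functor is fully faithful. For $U\in\Rep_n$, the object $\kappa\otimes U$ is a retract of $\kappa\otimes S^\vee\otimes(S\otimes U)$. By Theorem~\ref{t:generation}, $\kappa$ therefore generates the same thick tensor ideal in $\Rep_n'$ as in $\Rep_n$. So the second functor becomes an equivalence after localizing at $\kappa$, and hence after localizing at $K$. We have shown that
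$$ \LL:=\PP_K\ \stackrel{\simeq}{\lrar}\ \Ind(\Rep_n)_K. $$

Let $X\in\C$ have rank $n$, and let $\PP\lrar\C$ classify it. By Theorem~\ref{t:ch}, the space in part (1) is the space of tensor functors $\Ind(\Rep_n)\lrar\C$ under $\PP$. By Lemma~\ref{l:K} every such functor sends $K$ to a faithful object, so it factors uniquely through $\Ind(\Rep_n)_K\simeq\PP_K$. The space in question is thus the space of factorizations of $\PP\lrar\C$ through $\PP_K$. This is contractible, which proves (1).

The object $K$ is faithful in $\LL$. So $\LL$ is $p$-complete, the image of $X_+$ has rank $n$, and by Lemma~\ref{l:K} this pair is initial. It remains to show that each $U\in\Rep_n$ is $K$-local in $\Ind(\Rep_n)$.

Let $r:\Ind(\Rep_n)\lrar\Q$ be the tensor functor which extends the inclusion. Then
$$ \map(M,U)\simeq\map_\Q(rM,U) $$
for all $M\in\Ind(\Rep_n)$. If $K\otimes M=0$ then $rM=0$, because $V$ has rank $n$ in $\Q$. Hence $U$ is $K$-local, and $\Rep_n\lrar\LL$ is fully faithful.
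\end{proof}

\end{document}
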